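\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\sa}{\mathsf a}
\newcommand{\sW}{\mathsf W}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textit{#1.}\enspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

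\title[Hydrodynamic limit of the stochastic thin-film equation]{The stochastic thin-film equation: hydrodynamic limit and spreading under thermal noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the macroscopic behavior of the one-dimensional thin-film equation with thermal (space-time white) noise in the regime dominated by fluctuations. Started in local equilibrium, the film height converges to the solution of a deterministic second-order diffusion equation. This equation is driven by the entropic repulsion of the substrate, and its mobility is given by a variational formula. The original mobility may vanish at any order up to the cubic one of the no-slip condition, and it is cut off to linear growth above an arbitrary height. Without slip, droplets approach a Lorentzian profile whose width grows linearly in time, instead of following the law $t^{1/4}$ predicted by dimensional analysis. The main ingredient is a div-curl identity for stationary closed forms, whose proof requires no spectral gap for the degenerate dynamics.
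\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
The subject of this paper is the thin-film equation with thermal noise
\begin{equation}\label{stfe}
\partial_t u=-\partial_x\big(M(u)\,\partial_x^3u\big)+\sqrt{2N}\,\partial_x\big(\sqrt{M(u)}\,\dot W\big)\quad\mbox{for}\quad t>0,\ x\in\T:=\R/\Z .
\end{equation}
Here $u\ge0$ is the height of a viscous film, $\dot W$ is space-time white noise, and $N>0$ is the dimensionless temperature. We assume that the mobility $M\in C^\infty((0,\infty))$ is nondecreasing and that
\begin{equation}\label{mob}
c\min\{z^3,z\}\le M(z)\le Cz,\qquad |z^kM^{(k)}(z)|\le C_kM(z)\quad\mbox{for}\quad z>0,\ k\in\N .
\end{equation}
This covers the Hele-Shaw mobility $z$. It also covers the no-slip mobility $z^3$ and the Navier-slip mobility $z^3+\ell_{\rm s}z^2$, once they are continued linearly above an arbitrarily large height. Neither the noise nor the degeneracy at $z=0$ is regularized, and there is no interface potential.

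\medskip

We prove that, as $N\to\infty$, the height $u(t/N^2,\cdot)$ converges to the solution $\rho$ of
\begin{equation}\label{pde}
\partial_t\rho=\partial_x\big(\kappa(\rho)\,\partial_xU'(\rho)\big),\qquad U(\rho):=\frac{2\omega^3}{27\rho^2}
\end{equation}
(cf.~Theorem~\ref{th:main}). Here $-\omega=-2.338\ldots$ is the first zero of the Airy function and $\kappa$ is an effective mobility. In the no-slip case $\kappa(\rho)\sim c_0\rho^3$ far below the cut-off, so that \eqref{pde} becomes the logarithmic diffusion equation $\partial_t\rho=D\,\partial_x^2\log\rho$ with $D=\frac49\omega^3c_0$. A droplet of mass $m$ then spreads according to
\begin{equation}\label{law}
u(t,x)\approx\frac m\pi\sum_{k\in\Z}\frac{\ell(t)}{(x+k)^2+\ell(t)^2},\qquad \ell(t)=\frac{2\pi DN^2}{m}\,t
\end{equation}
(cf.~Corollary~\ref{cor:spread}). We first compare \eqref{law} with what has been expected.

\subsection{Dimensional analysis versus entropic repulsion}
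Equation~\eqref{stfe} goes back to Davidovitch, Moro, and Stone \cite{DMS} and to Gr\"un, Mecke, and Rauscher \cite{GMR}. In \cite{DMS} the time derivative is balanced against the noise term. For $M(z)=z^3$ this gives the width $\ell\sim(Nmt)^{1/4}$ in place of Tanner's law $\ell\sim t^{1/7}$, in agreement with simulations on a fixed mesh. The prediction concerns droplets with $\ell\gg u^2/N$. Gess and Gnann \cite[\S6]{GG} posed the problem of analyzing this self-similar regime rigorously.

\medskip

The mathematical literature has mainly dealt with the construction of solutions. For spatially colored noise we refer to Fischer and Gr\"un \cite{FG}, Gess and Gnann \cite{GG}, and Dareiotis, Gess, Gnann, and Gr\"un \cite{DGGG}. With white noise the equation is singular. Gess, Gvalani, Kunick, and Otto \cite{GGKO} formulated it through detailed balance with respect to a Gibbs measure on positive profiles, and Gvalani and Tempelmayr \cite{GT} estimated the renormalized model in the nondegenerate case. Gess, Otto, and Sauerbrey \cite{GOS} recently constructed the degenerate dynamics by means of a Dirichlet form, and we use their notion of solution. To our knowledge, no macroscopic evolution law has been derived for this dynamics.

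\medskip

Dimensional analysis misses the following effect. A film of mean height $\rho$ has fluctuations of size $\rho$ on the lateral scale $\rho^2/N$. In the regime $\ell\gg\rho^2/N$ it therefore comes close to the substrate at many places, and the constraint $u\ge0$ costs the free energy $N^2U(\rho)$ per unit length. This is the entropic repulsion of Helfrich \cite{Helfrich} and of Fisher and Fisher \cite{FF}; the Airy function appears in this context in \cite{AS}. The resulting pressure moves mass on the time scale $N^{-2}$, whereas the noise term alone would need the time $N^{-1}$. It scales like a van der Waals pressure, for which logarithmic diffusion is classical \cite{deGennes}. Hydrodynamic limits of conservative lattice interfaces with constant mobility and without a wall are due to Nishikawa \cite{Nishikawa}, and equilibrium fluctuations above a wall to Zambotti \cite{Zambotti}.

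\subsection{Weak formulation and main result}
We use the variables $h(t,y):=u(t/N^2,y/N)$, where $y\in\T_N:=\R/N\Z$. Let $\sW_N$ be the Brownian loop measure on $C(\T_N)$: the value $h(0)$ is distributed according to $(2\pi N)^{-1/2}\d z$ and $h-h(0)$ is an independent Brownian bridge. Put $\mu_N:=\ind_{\{h>0\}}\sW_N$. For continuous $\lambda\colon\T\to(0,\infty)$ we define the probability measures
\[
\nu_{N,\lambda}:=Z_{N,\lambda}^{-1}\exp\Big(-\int_{\T_N}\lambda(y/N)\,h(y)\,\d y\Big)\mu_N,\qquad\nu_N:=\nu_{N,1}.
\]
A \emph{cylinder function} on $C(\T_N)$ or $C(\R)$ has the form $F(h)=\hat F(\langle h,k_1\rangle,\dots,\langle h,k_n\rangle)$ with $\hat F\in C^1_b$ and $k_i\in C_c^\infty$. We write $DF:=\sum_i(\partial_i\hat F)\,k_i$ and $\nabla_yF:=\partial_yDF(y)$. The form
\[
\cE_N(F):=\int\!\!\int_{\T_N}M(h(y))\,|\nabla_yF|^2\,\d y\,\nu_N(\d h)
\]
is closable in $L^2(\nu_N)$ (cf.~\S\ref{sec:entropy}). We denote the generator of its closure by $\mathcal L_N$.

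\begin{definition}\label{def:sol}
Let $f_0$ be a probability density with respect to $\nu_N$. The solution of \eqref{stfe} with initial law $f_0\nu_N$ is given by the laws $f_t\nu_N$ of $h(t,\cdot)$, where $f_t:=e^{tN^2\mathcal L_N}f_0$.
\end{definition}

This is the periodic version of the formulation in \cite{GGKO,GOS}. The mass is conserved, and the weight $e^{-\int h}$ in $\nu_N$ only serves to treat all masses at once.

\medskip

The operator $H_\lambda:=-\frac12\partial_z^2+\lambda z$ on $(0,\infty)$, with $\lambda>0$ and Dirichlet boundary condition, has the normalized ground state $\sa(z)\propto\mathrm{Ai}((2\lambda)^{1/3}z-\omega)$ with eigenvalue $P(\lambda):=\frac\omega2(2\lambda)^{2/3}$. Let $\sW_{[a,b]}$ be the Wiener measure with Lebesgue-distributed starting point. The Ferrari-Spohn measure $\pi_\lambda$ \cite{FS} is the probability measure on $C(\R)$ whose marginal on $[a,b]$ is
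\begin{equation}\label{fs}
e^{P(\lambda)(b-a)}\,\sa(h(a))\,\sa(h(b))\,e^{-\lambda\int_a^bh}\,\ind_{\{h>0\}}\,\sW_{[a,b]}.
\end{equation}
We write $E_\lambda$ for its expectation. Its mean height $P'(\lambda)$ equals $\rho$ for $\lambda=\lambda(\rho):=-U'(\rho)$, and
\begin{equation}\label{legendre}
U(\rho)=\sup_{\lambda>0}\big(P(\lambda)-\lambda\rho\big),\qquad P(\lambda(\rho))=3U(\rho).
\end{equation}
With $\tau_yh:=h(\cdot+y)$ and $\bar\nabla G:=\int_\R(\nabla_yG)\circ\tau_{-y}\,\d y$, the effective mobility is
\begin{equation}\label{kappa}
\kappa(\rho):=\inf_GE_{\lambda(\rho)}\big[M(h(0))\,(1+\bar\nabla G)^2\big],
\end{equation}
where $G$ ranges over all cylinder functions. It is smooth and positive by Corollary~\ref{cor:kappa}. Hence, by the maximum principle and classical theory \cite{LSU}, equation~\eqref{pde} has a unique global smooth positive solution for smooth positive initial data.

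\begin{theorem}[hydrodynamic limit]\label{th:main}
Assume \eqref{mob}. Let $\rho$ solve \eqref{pde} with positive initial value $\rho_0\in C^\infty(\T)$. Suppose that the initial laws, which depend on $N$, have relative entropy
\begin{equation}\label{prepared}
H\big(f_0\nu_N\,\big|\,\nu_{N,\lambda(\rho_0)}\big)=o(N)\quad\mbox{as}\quad N\to\infty .
\end{equation}
Then $H(f_t\nu_N\,|\,\nu_{N,\lambda(\rho(t,\cdot))})=o(N)$ for every $t\ge0$. In particular, for every $\psi\in C(\T)$,
\[
\lim_{N\to\infty}E\,\Big|\int_\T\psi(x)\,\big(u(t/N^2,x)-\rho(t,x)\big)\,\d x\Big|=0 .
\]
\end{theorem}

For $M(z)=z$ one has $\kappa(\rho)=\rho$, and \eqref{pde} reads $\partial_t\rho=-\frac29\omega^3\partial_x^2\rho^{-2}$. In the no-slip case we let the mass $m$ tend to zero. After dividing $u$ by $m$, this amounts to sending the cut-off height to infinity.

\begin{corollary}[spreading law without slip]\label{cor:spread}
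Assume in addition that $M(z)\le z^3$ and that $M(z)/z^3\to1$ as $z\searrow0$. Then $\kappa(\rho)/\rho^3\to c_0$ as $\rho\searrow0$, where $c_0\in(0,\infty)$ does not depend on $M$. Put $D:=\frac49\omega^3c_0$ and
\[
w(t,x):=\sum_{k\in\Z}\frac{2Dt}{(x+k)^2+(2\pi Dt)^2}=\frac{\sinh(4\pi^2Dt)}{\cosh(4\pi^2Dt)-\cos(2\pi x)} .
\]
Let $w_0^m$ be any smooth positive probability densities converging weakly to $\delta_0$ as $m\searrow0$, and let \eqref{prepared} hold with $\rho_0=mw_0^m$. Then for $t>0$ and $\psi\in C(\T)$,
\[
\lim_{m\searrow0}\lim_{N\to\infty}E\,\Big|\int_\T\psi(x)\,\big(m^{-1}u(mt/N^2,x)-w(t,x)\big)\,\d x\Big|=0 .
\]
\end{corollary}

\begin{remark}
We do not prove Theorem~\ref{th:main} for mobilities of superlinear growth. In Corollary~\ref{cor:spread} the cut-off and the precursor film are removed only after the limit $N\to\infty$.
\end{remark}

That mass moves on the time scale $N^{-2}$ does not depend on the cut-off. The next statement applies to $M(z)=z^3$ itself, and it shows that the thinnest part of any nonconstant profile fills up on this scale.

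\begin{proposition}[mobilities without cut-off]\label{prop:uncut}
Let $M$ be continuous and polynomially bounded with $M(z)\ge c\min\{z^3,z\}$, and assume \eqref{prepared}. There is $C<\infty$ such that for all intervals $I\subseteq\T$ and all $T>0$,
\[
\liminf_{N\to\infty}\frac1{T|I|}\int_0^T\!\!\int_IE\,u(t/N^2,x)\,\d x\,\d t\ge\Big(\int_\T\rho_0^{-2}\,\d x+\frac C{|I|\sqrt T}\Big)^{-1/2}.
\]
\end{proposition}

\subsection{Separation of scales}
The dynamics is of non-gradient type in the sense of Varadhan \cite{Varadhan} and Quastel \cite{Quastel}, and \eqref{kappa} is the analogue of their variational formula. We combine the entropy production bound of Guo, Papanicolaou, and Varadhan \cite{GPV} with Yau's relative entropy \cite{Yau,FUY}. The argument is arranged as a two-scale limit \cite{Allaire} of the force $N\nabla\log f_t$, followed by a weak-strong estimate with concentration defects in the spirit of \cite{BDS}.

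\medskip

Two steps of this scheme break down for \eqref{stfe}. First, distant regions are usually compared by sending a constant flux between them. This costs $\int M(h)^{-1}$, which has infinite expectation under $\pi_\lambda$ without slip. We instead translate the film between two windows, at the cost $\int h^2/M(h)$, and absorb the displacement by Brownian scaling inside the windows.

Second, Varadhan's classification of closed forms rests on a sharp spectral gap and on a lattice structure \cite{Varadhan,VY}, and neither is available here. We bound potentials only in probability, by log-concavity. The logarithm lost through $\int h^{-3}$ is recovered along a subsequence of scales. We then localize by an argument related to the Caccioppoli inequality of Giunti, Gu, and Mourrat \cite{GGM}. Conditional expectations have infinite energy in the continuum, so we replace them by a smooth gluing of paths.

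\subsection{Outline}
In \S\ref{sec:equilibrium} we study the equilibrium states and their pressure. In \S\ref{sec:divcurl} we prove the div-curl identity (Proposition~\ref{prop:divcurl}). Uniform bounds and the two-scale limit are the subject of \S\ref{sec:bounds}, and the main results are proved in \S\ref{sec:limit}. Open questions are collected in \S\ref{sec:conclude}.

\subsection{Notation and conventions}
\subsubsection*{Paths}
We write $\cF_B$ for the $\sigma$-algebra generated by $h|_B$. A function is \emph{local} if it is $\cF_B$-measurable for a compact interval $B$. For a function $F$ of the path we put $F_y:=F\circ\tau_y$, and $M_y:=M(h(y))$.

\subsubsection*{Test functions}
We fix $0\le\varphi\in C_c^\infty((0,1))$ with $\int\varphi=1$ and put $\eta(y):=\int_{-\infty}^y\varphi$.

\subsubsection*{Constants}
The constants $c,C\in(0,\infty)$ may change from line to line. In \S\ref{sec:equilibrium} and \S\ref{sec:divcurl} they may depend on $\lambda$. They never depend on $N$ or on the length $L$ used in \S\ref{sec:divcurl}.

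\section{Equilibrium states}\label{sec:equilibrium}

\subsection{The Ferrari-Spohn measure}
Under $\pi_\lambda$ the path is the stationary reversible diffusion $\d h=(\log\sa)'(h)\,\d y+\d B$. We write $\rho=P'(\lambda)$ and use the following facts.
\begin{enumerate}
\item[(E1)] The density of $h(0)$ is $\sa^2$. We have $cz\le\sa(z)\le Cz$ on $(0,2]$, $\int_z^\infty\sa^2\le C\sa(z)^2$ for $z\ge2$, and $\sa(z)\le\exp(-\beta z^{3/2}+C(1+z))$ with $\beta:=\frac23\sqrt{2\lambda}$.
\item[(E2)] As $H_\lambda$ has a spectral gap, the correlation of an $\cF_{(-\infty,0]}$-measurable and an $\cF_{[r,\infty)}$-measurable variable is at most $e^{-cr}$. The usual moment bound for mixing processes gives $E_\lambda|\int_0^r(h-\rho)|^8\le Cr^4$ for $r>0$.
\item[(E3)] For $k\in C_c^\infty$ we have $E_\lambda\exp\langle h,k'\rangle\le\exp(\frac12\|k\|_2^2)$. Indeed, the drift cancels when the forward and backward equations are subtracted \cite{LZ}, so that $\int k\,\d h$ is the mean of two Wiener integrals of variance $\|k\|_2^2$.
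\item[(E4)] $\pi_\lambda(\min_{[0,1]}h<\eps)\le C\eps$. This follows from \eqref{fs}, since the minimum and the endpoint of a Brownian motion have a bounded joint density.
\item[(E5)] For $0\le e\in C_c^\infty$ put $R_e:=\ind_{\{h>e\}}\exp(-\langle h,e''\rangle-\frac12\|e'\|_2^2)$. By the Cameron-Martin formula, the law of $h+e$ has the density $e^{\lambda\int e}R_e$ with respect to $\pi_\lambda$.
\end{enumerate}

\subsection{Conditioning on the mass}
For $B=[a,b]$ let $m_B:=\int_Bh$, and let $\cG_B$ be generated by $m_B$ and the path outside $(a,b)$. A \emph{fiber} is a set of positive paths on which these data are fixed. Under $\pi_\lambda$ and under $\nu_N$, the conditional law given $\cG_B$ is the Brownian bridge conditioned to have area $m_B$ and to be positive. We denote this kernel by $\gamma_B$.

We call $\Psi=\hat\Psi(h;\langle h,k_1\rangle,\dots,\langle h,k_n\rangle)$ \emph{$B$-cylindrical} if $\hat\Psi$ is $\cG_B$-measurable in its first argument and uniformly bounded in $C_b^1$ in the others. For $y\in B$ we put $\nabla_y\Psi:=\sum_i(\partial_i\hat\Psi)\,k_i'(y)$. Such a $\Psi$ can be approximated by cylinder functions with the same uniform bound, with gradients converging in $L^2(M_y\ind_B(y)\,\d y\,\d\pi_\lambda)$. To see this, approximate $h\mapsto\hat\Psi(h;\cdot)$ by simple functions, and note that $\cG_B$ is generated by the $\langle h,k\rangle$ with $k$ constant on $B$.

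\begin{lemma}[Poincar\'e inequalities]\label{lem:poincare}
Let $K$ be a convex Borel subset of a fiber with $\gamma_B(K)>0$, and let $\gamma:=\gamma_B(\cdot\,|K)$. For every cylinder function $\Psi$,
\begin{align}
\int|\Psi-\gamma(\Psi)|^2\,\d\gamma&\le C_B\int\!\!\int_B|\nabla_y\Psi|^2\,\d y\,\d\gamma,\label{poincare2}\\
\int|\Psi-\gamma(\Psi)|\,\d\gamma&\le2\int\sup_j\Big|\int_Bj(y)\,\nabla_y\Psi\,\d y\Big|\,\d\gamma,\label{poincare1}
\end{align}
where $C_B$ depends only on $|B|$, and $j$ ranges over the functions $\int_a^{\,\cdot}(h_1-h_2)$ with $h_1,h_2\in K$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:poincare}]
Let $\hat\gamma$ be the image of $\gamma$ under $h\mapsto(\langle h,k_i\rangle)_i$, and let $\hat K$ be the closure of the image of $K$, a compact convex set. By \cite{Borell}, $\hat\gamma$ has a log-concave density with respect to the image of the Gaussian bridge with prescribed area. The Cameron-Martin directions of this bridge are the $-j'$ with $j\in H^2_0(B)$, and $\langle D\Psi,-j'\rangle=\int j\nabla\Psi$. So \eqref{poincare2} is the Brascamp-Lieb inequality \cite{BL}.

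For \eqref{poincare1} we use a standard argument (cf.~\cite{LS,Bobkov}). Put $\hat\Psi_\eps(v):=\sup_{v'\in\hat K-\hat K}\hat\Psi(v+\eps v')$, $A_s:=\{\hat\Psi>s\}\cap\hat K$, and $p_s:=\hat\gamma(A_s)$. Since $(1-\eps)A_s+\eps\hat K\subseteq\{\hat\Psi_\eps>s\}$, log-concavity gives $\hat\gamma(\hat\Psi_\eps>s)\ge p_s^{1-\eps}\ge p_s+\eps p_s(1-p_s)$. Integration in $s$ yields $\int(\hat\Psi_\eps-\hat\Psi)\,\d\hat\gamma\ge\frac\eps2\iint|\hat\Psi(v)-\hat\Psi(v')|\,\d\hat\gamma\,\d\hat\gamma$. Divide by $\eps$ and let $\eps\searrow0$.
\end{proof}

\begin{lemma}[stationary states]\label{lem:gibbs}
A translation invariant probability measure $Q$ on $C(\R;(0,\infty))$ with $Q\gamma_B=Q$ for all $B$ is a mixture of the measures $\pi_\lambda$, $\lambda>0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gibbs}]
Invariant events belong to every $\cG_B$ up to null sets, so we may assume that $Q$ is ergodic. The hypothesis for $B=[a,b]$ and for a larger interval shows that the marginal on $B$ has the form $\ind_{\{h>0\}}g_B(h(a),h(b),m_B)\,\sW_B$. Let $0\le e\in C_c^\infty$ with $s:=\int e$, and let $F\ge0$ be local. For large $B$ the Cameron-Martin formula gives
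\[
I_e(F):=\int F(h-e)\,R_e\,\d Q=\int_{\{h>0\}}F\,g_B(h(a),h(b),m_B+s)\,\d\sW_B .
\]
Thus $I_e$ depends on $e$ only through $s$, and $I_e(FG_y)=I_{e(\cdot-y)}(FG_y)$. Take $F,G\ge0$ bounded, local, and vanishing when $\max_{\operatorname{supp}e}h$ is large. Averaging over large $y$ gives $I_e(F)\,Q(G)=Q(F)\,I_e(G)$. Hence $I_e=\sigma(s)Q$ with $\sigma(s)<\infty$, and $\sigma(s)>0$ because $Q(h>e)>0$. This means that $g_B(\cdot,\cdot,m+s)=\sigma(s)g_B(\cdot,\cdot,m)$ almost everywhere. Therefore $\sigma$ is measurable and multiplicative, that is, $\sigma(s)=e^{-\lambda s}$ with $\lambda\in\R$. So, given $h(\pm R)$, the path on $[-R,R]$ is a Brownian bridge weighted by $\ind_{\{h>0\}}e^{-\lambda\int h}$.

If $\lambda\le0$, the weight is increasing in $h$, and by Pitt's inequality \cite{Pitt} the weighted bridge dominates the free one. As $R\to\infty$ we get $Q(h(0)\le A)\le\frac12$ for all $A$, which is impossible. So $\lambda>0$. The kernel of $e^{-R(H_\lambda-P(\lambda))}$ at $(z,\cdot)$ converges to $\sa(z)\sa$ in $L^2$, locally uniformly in $z>0$, and the values $h(\pm R)$ are tight in $(0,\infty)$. Letting $R\to\infty$ gives $Q=\pi_\lambda$.
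\end{proof}

\subsection{The pressure}
Let $\mathcal X$ be the class of functions
\begin{equation}\label{classx}
\chi(h)=G(h)\,\inf_{y\in\R}\big(\vartheta(h(y))+\operatorname{dist}(y,I)\big),
\end{equation}
where $G$ is a cylinder function, $\vartheta\in C_c^\infty((0,\infty);[0,1])$, and the interior of the compact interval $I$ contains $[0,1]$ and the supports of the kernels of $G$. Such a $\chi$ is local and vanishes unless $h(I)\subseteq\operatorname{supp}\vartheta$.

\begin{lemma}[pressure identity]\label{lem:pressure}
For $\chi,\chi^*\in\mathcal X$ there are bounded local functions $Y,Y^*$ with
\begin{equation}\label{meanY}
E_\lambda Y=P(\lambda)\,E_\lambda\chi,\qquad E_\lambda Y^*=P(\lambda)\,E_\lambda\chi^*\quad\mbox{for all}\quad\lambda>0,
\end{equation}
and with the following property. If $a<b<a+N$ have sufficiently large distance in $\T_N$, then for all cylinder functions $F$,
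\begin{equation}\label{pair}
\int\chi_a\chi_b^*\int_a^{b+1}j\,\nabla_yF\,\d y\,\d\nu_N=\int F\,(Y_a\chi_b^*-\chi_aY_b^*)\,\d\nu_N .
\end{equation}
Here the flux $j$ equals $h$ on $[a+1,b]$, and it is bounded on $[a,a+1]\cup[b,b+1]$ where $\chi_a\chi_b^*\ne0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pressure}]
For smooth $v$ with $v'$ compactly supported and for small $s$ put
\[
T_s^vh(y):=(1-sv'(y))^{-1/2}\,h(y-sv(y)).
\]
This map preserves positivity. If $h$ is a Brownian motion, then $g=T_s^vh$ solves $\d g=kg\,\d y+\d B$ with $k=sv''/(2-2sv')$. As $\int k=0$, the formulas of Girsanov and It\^o show that the law of $g$ has the density
\begin{equation}\label{girsanov}
\exp\Big(-\frac12\int(k'+k^2)g^2\Big)=1-\frac s4\int v'''g^2+O(s^2)
\end{equation}
with respect to Wiener measure. The same holds for $\sW_N$ if $v$ vanishes on an arc.

The difference quotients of $\chi\circ T_s^\eta$, $\chi^*\circ T_s^{1-\eta}$, $\chi(\cdot+s\varphi)$, and $\chi^*(\cdot+s\varphi)$ at $s=0$ are uniformly bounded and local. Along a sequence $s\searrow0$ they have weak-$*$ limits with respect to Wiener measure, which we call $\dot\chi$, $\dot\chi^*$, $\partial\chi$, and $\partial\chi^*$. With $q:=\langle h,\varphi\rangle$ and $w:=\frac14\langle h^2,\varphi''\rangle-\frac32\|\varphi\|_2^2-\frac32q\langle h,\varphi''\rangle$ we define
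\[
Y:=-\dot\chi+\tfrac32q\,\partial\chi-w\chi,\qquad Y^*:=\dot\chi^*+\tfrac32q\,\partial\chi^*-w\chi^*.
\]

Let $v:=\eta(\cdot-a)-\eta(\cdot-b)$ and $\tilde F:=F\chi_a\chi_b^*e^{-\int h}\ind_{\{h>0\}}$. We differentiate $\int\tilde F\circ T_s^v\,\d\sW_N$ at $s=0$ by means of \eqref{girsanov}. To the result we add the Cameron-Martin integration by parts formulas for $-\frac32q_a\tilde F$ in the direction $\varphi(\cdot-a)$ and for $\frac32q_b\tilde F$ in the direction $\varphi(\cdot-b)$. There are no boundary terms, because $\chi_a\chi^*_b$ confines $h$ to a compact subset of $(0,\infty)$ on both windows. Altogether $F e^{-\int h}$ is differentiated in the direction
\[
-vh'+\tfrac12v'h-\tfrac32q_a\varphi(\cdot-a)+\tfrac32q_b\varphi(\cdot-b)=-j',
\]
where $j:=vh-\frac32\int_a^{\,\cdot}\big(\varphi(\cdot-a)(h-q_a)-\varphi(\cdot-b)(h-q_b)\big)$. This flux has the stated properties, and the direction preserves the mass. The remaining terms form the right-hand side of \eqref{pair}.

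For \eqref{meanY} we apply \eqref{girsanov} with $v=\eta$ to the product of $\chi$ and the density in \eqref{fs}, on a large interval $[-R,R]$. The path $T_s^\eta h$ on this interval is built from $h$ on $[-R,R-s]$, and its area is larger by $\frac32sq+o(s)$. Hence
\[
e^{P(\lambda)s}E_\lambda\big[\chi(T_s^\eta h)\,e^{-\frac32\lambda sq}\big]=E_\lambda\big[\chi\,(1-\tfrac s4\langle h^2,\varphi''\rangle)\big]+o(s).
\]
We differentiate and use $E_\lambda[q\,\partial\chi+\|\varphi\|_2^2\chi]=E_\lambda[q\chi(\lambda-\langle h,\varphi''\rangle)]$. This gives $E_\lambda Y=P(\lambda)E_\lambda\chi$. For $v=1-\eta$ the underlying interval is $[-R-s,R]$, and the same computation gives the formula for $Y^*$.
\end{proof}

\section{The effective mobility}\label{sec:divcurl}

In this section $\lambda$ is fixed, $E=E_\lambda$, and $\rho=P'(\lambda)$. Forces belong to $\cH:=L^2(M_0\,\d\pi_\lambda)$ and fluxes to $\cH':=L^2(M_0^{-1}\d\pi_\lambda)$. Both norms are denoted by $\|\cdot\|$.

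\begin{definition}
A force $\xi\in\cH$ is \emph{closed} if $\inf_\Psi E\int_BM_y|\xi_y-\nabla_y\Psi|^2\,\d y=0$ for every compact interval $B$, where $\Psi$ ranges over the cylinder functions. A flux $J\in\cH'$ is \emph{divergence-free} if $E[J\,\bar\nabla G]=E\int J_y\nabla_yG\,\d y$ vanishes for every cylinder function $G$.
\end{definition}

The closed forces form a closed subspace of $\cH$ that contains the constants and all $\bar\nabla G$. The flux $h(0)$ belongs to $\cH'$, since
\begin{equation}\label{cost}
z^2/M(z)\le C(z+z^{-1}).
\end{equation}
It is divergence-free by stationarity, because $\int h(y)\nabla_yG\,\d y=-\frac{\d}{\d y}G_y|_{y=0}$.

\begin{proposition}[div-curl identity]\label{prop:divcurl}
If $\xi$ is closed and $J$ is divergence-free, then
\[
E[J\xi]=\rho^{-1}\,E[J]\;E[h(0)\xi].
\]
\end{proposition}

We first show that, up to a constant, $\xi$ has a potential of size $o(L^{3/2})$ on suitable intervals of length $L$. We then show that the gradient of such a potential is almost orthogonal to $J$.

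\subsection{Small potentials}

\begin{lemma}\label{lem:small}
Let $\xi$ be closed and $\delta>0$. There are arbitrarily large $L$, numbers $\alpha=\alpha(L)$, and cylinder functions $\Psi$ such that
\[
|\Psi|\le\delta L^{3/2}\quad\mbox{and}\quad E\int_0^LM_y\,|\nabla_y\Psi-(\xi_y-\alpha)|^2\,\d y\le\delta(1+\alpha^2)L .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Fix $k_0\in\N$ and $A>1$, to be chosen at the end. Let $L=2^i$, $B=[0,L]$, $\eps=2^{-i-k_0}$, and $\xi^\eps:=\xi\ind_{\{h(0)\ge\eps\}}$. We put $\alpha:=E\xi^\eps$. Note that $\xi$ itself need not be integrable.

\proofstep{Step 1: Oscillation of averages}
Let $S_0:=[1,\infty)$ and $S_k:=[2^{-k},2^{1-k})$ for $k\ge1$. For an interval $I$ define
\[
e_k:=E[M_0\xi^2\ind_{S_k}(h(0))],\quad X_k(I):=\int_I\xi_y\ind_{S_k}(h(y))\,\d y,\quad r_k(I):=\int_Ig_k(h(y))\,\d y,
\]
where $g_k:=\ind_{S_k}/M$. By \eqref{mob} and (E1) we have $\bar g_k:=Eg_k(h(0))\le C$. The $H^{-1}$ bound for additive functionals of a reversible diffusion \cite{KV} and (E1) give
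\[
\operatorname{Var}r_k(I)\le4|I|\int_0^\infty\sa(z)^{-2}\Big(\int_0^z(g_k-\bar g_k)\,\sa^2\Big)^2\d z\le C2^k|I| .
\]
Let $|I|=2^l$ with $l\in\Z$. Write $X,r$ for the values of $X_k,r_k$ on $I$, and $X^\pm,r^\pm$ for those on its halves $I^\pm$. With the convention $0/0=0$,
\[
\Delta:=\frac{(X^+)^2}{r^+}+\frac{(X^-)^2}{r^-}-\frac{X^2}r=\frac{(r^-X^+-r^+X^-)^2}{r^+r^-r}\ge0 .
\]
By the Cauchy-Schwarz inequality, $E[X^2/r]\le2^le_k$. By stationarity the numbers $d_{k,l}:=2^{-l}E\Delta$ telescope in $l$, so $\sum_ld_{k,l}\le e_k$. In particular $d_l:=\sum_kd_{k,l}$ is summable. Moreover,
\[
|X^+-X^-|=\Big|\frac{2(r^-X^+-r^+X^-)}r+\frac{(r^+-r^-)X}r\Big|\le\sqrt{r\Delta}+|r^+-r^-|^{1/2}\frac{|X|}{\sqrt r}.
\]
We take expectations, use $E|r^+-r^-|\le C2^l\min\{1,2^{(k-l)/2}\}$, and sum over $k\le i+k_0$. This gives
\[
o_{i,l}:=2^{-l}E\Big|\int_{I^+}\xi^\eps_y\,\d y-\int_{I^-}\xi^\eps_y\,\d y\Big|\le C\sqrt{(i+k_0)d_l}+C\sum_{k\le i+k_0}\sqrt{e_k}\,\min\{1,2^{(k-l)/4}\}.
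\]
Define
\[
\Theta_i:=\sum_{l\le i+1}2^{(l-i)/4}o_{i,l},\qquad c_i:=\big\|E[\xi|\cF_{[-8L,8L]}]-E[\xi|\cF_{[-L,L]}]\big\|^2 .
\]
The terms containing $e_k$ contribute $o(1)$ to $\Theta_i$ by dominated convergence, since $e_k\to0$. The sequence $c_i+\sum_{l\le i+1}2^{(l-i)/4}d_l$ is summable in $i$, and therefore it is $o(1/i)$ along a subsequence. We restrict $i$ to this subsequence. Then $\Theta_i\to0$ and $ic_i\to0$.

\proofstep{Step 2: The mean value}
Let $\tilde\cF:=\cF_{[-L,2L]}$ and $\hat\cF:=\cF_{[-L,6L]}$. Put $V:=L^{-1}\int_B\xi^\eps_y\,\d y$ and $\tilde V:=E[V|\tilde\cF]$. We claim that $E|\tilde V-\alpha|\to0$. Since $E[M_0^{-1}\ind_{\{h(0)\ge\eps\}}]\le C(i+k_0)$, the Cauchy-Schwarz inequality gives
\[
E\big|E[V|\hat\cF]-\tilde V\big|+E\big|E[V_{4L}|\hat\cF]-\tilde V_{4L}\big|\le C\sqrt{(i+k_0)c_i}\to0 .
\]
Also $E|V-V_{4L}|\le8o_{i,i+1}\to0$. Hence $E|\tilde V-\tilde V_{4L}|\to0$. The variable $\tilde V_{4L}$ is $\cF_{[3L,6L]}$-measurable with mean $\alpha$, so (E2) gives $E|E[\tilde V_{4L}|\tilde\cF]-\alpha|\le Ce^{-cL}\eps^{-3/2}\|\xi\|\to0$. Conditioning on $\tilde\cF$ proves the claim.

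\proofstep{Step 3: Conclusion}
Consider the convex set
\[
K:=\Big\{\min_Bh\ge\eps,\quad\Big|\int_y^{y'}(h-\rho)\Big|\le AL^{1/4}|y-y'|^{1/4}\ \mbox{ for all }y,y'\in B\Big\}.
\]
By (E4), (E2), and Kolmogorov's criterion, $\pi_\lambda(K^c)\le C2^{-k_0}+CA^{-8}$. Choose a cylinder function $\Psi^0$ with $E\int_BM_y|\nabla_y\Psi^0-(\xi_y-\alpha)|^2\,\d y\le\eps^3$. By the Markov property, $\tilde\Psi:=E[\Psi^0|\tilde\cF]$ is $B$-cylindrical, and $\nabla_y\tilde\Psi=E[\nabla_y\Psi^0|\tilde\cF]$ on $B$.

We apply \eqref{poincare1} on each fiber. The functions $j$ appearing there satisfy $|j|\le2A\sqrt L$, and they oscillate by at most $2A\sqrt L\,2^{(l-i)/4}$ on intervals of length $2^l$. On $K$ we have $E[\xi_y|\tilde\cF]=E[\xi_y^\eps|\tilde\cF]$ for $y\in B$. We expand the latter function of $y$ in the Haar basis of $B$. With $\bar\Psi:=\gamma_B(\tilde\Psi|K)$, set to zero where $\gamma_B(K)=0$, we find
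\[
E\big[\ind_K|\tilde\Psi-\bar\Psi|\big]\le CAL^{3/2}\big(\Theta_i+E|\tilde V-\alpha|+L^{-1/2}\big)=o(L^{3/2}).
\]
Let $\mathsf t\in C^1(\R)$ satisfy $|\mathsf t|\le\delta L^{3/2}$, $0\le\mathsf t'\le1$, and $\mathsf t'(s)=1$ for $|s|\le\frac\delta2L^{3/2}$. Put $\Psi:=\mathsf t(\tilde\Psi-\bar\Psi)$, and let $\mathcal A$ be the event that $\mathsf t'(\tilde\Psi-\bar\Psi)\ne1$. Then $\pi_\lambda(\mathcal A)\le\pi_\lambda(K^c)+o(1)$. As $E[\xi|\cF_{[-L,L]}]\to\xi$ in $\cH$, we obtain
\[
E\int_BM_y|\nabla_y\Psi-(\xi_y-\alpha)|^2\,\d y\le o(L)+2(1+\alpha^2)\int_BE\big[\ind_{\mathcal A}M_y(1+\xi_y^2)\big]\,\d y .
\]
The variables $M_y(1+\xi_y^2)$ are integrable and identically distributed. So the right-hand side is eventually less than $\frac\delta2(1+\alpha^2)L$ if $k_0$ and $A$ are large. Finally we approximate the $B$-cylindrical function $\Psi$ by a cylinder function.
\end{proof}

\subsection{Gluing of paths}
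We now replace the path on a half-line by an independent one. The new path has to depend smoothly on the old one, and its law has to be comparable to $\pi_\lambda$ even if the old path is high at the junction.

Let $\theta$ be smooth and nonincreasing, with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$. Put $\ell=\ell(h):=\langle h,|\theta'|\rangle$ and $\mathsf p_z(y):=(\sqrt z-\sqrt{\lambda/2}\,(y-2))_+^2$. Fix $z_0\ge2$ with $\mathsf p_{z_0}(3)\ge1$, and $s_0>0$ with $s_0|\varphi''|\le\lambda$.

Let $Z$ be the following process, independent of $h$. It vanishes on $(-\infty,1]$. On $[1,2]$ it is the Wiener integral $\int_1^y\sqrt{1-\theta^2}\,\d B$, conditioned on $\sup|Z|\le1$ and $Z(2)\ge\frac12$. On $[2,\infty)$ it continues as the Ferrari-Spohn diffusion, so that its law there is at most $C\pi_\lambda$. For $s\in[0,s_0]$ define
\begin{equation}\label{glue}
\tilde h(y):=Z(y)+\begin{cases}\theta(y)h(y)+\int_0^y|\theta'|h+z_0\eta(y)&\mbox{for }y\le2,\\ \mathsf p_{\ell+z_0}(y)+s\varphi(y-2)&\mbox{for }y\ge2.\end{cases}
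\end{equation}
Then $\tilde h=h$ on $(-\infty,0]$, $\tilde h\ge h$ on $[0,1]$, and $\tilde h\ge1+\theta h$ on $[1,3]$. Let $m_1:=\langle h,k\rangle$ for a fixed $k\in C_c^\infty$ with $k\ge\ind_{[0,2]}$, let $m_2:=\langle h,(\theta-\theta^2)'\rangle$, and put
\[
\Lambda:=\exp\big(C_0(1+m_1^2)^{5/8}+C_0(1+m_2^2)^{5/6}\big).
\]
By (E1) and (E3), all moments of $\Lambda$ are finite.

\begin{lemma}\label{lem:glue}
If $C_0$ is large, then $E[\Lambda^{-1}F(\tilde h)\,|\,\cF_{(-\infty,0]}]\le E[F\,|\,\cF_{(-\infty,0]}]$ for all measurable $F\ge0$ and all $s\in[0,s_0]$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
We first condition on $h$ and $Z|_{[0,2]}$. On $[2,\infty)$ we have $\tilde h=Z+e$ with a convex function $e$. By \eqref{fs} and the Cameron-Martin formula, the density of this path with respect to the Ferrari-Spohn diffusion started at $\tilde h(2)$ is at most
\[
\frac{\sa(\tilde h(2))}{\sa(Z(2))}\exp\Big(\int_2^\infty\big(\lambda e+\tfrac12|e'|^2\big)+\int_2^\infty e'\,\d Z\Big)\le\sa(\tilde h(2))\,e^{\beta\ell^{3/2}+C(1+\ell)} .
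\]
Here we used $\int_2^\infty(\lambda\mathsf p_z+\frac12|\mathsf p_z'|^2)=\beta z^{3/2}$ and $\int e'\,\d Z=|e'(2)|Z(2)-\int e''Z\le|e'(2)|$.

Next consider $[0,2]$, given $h(0)=z$. We write the law of $h$ by \eqref{fs} in terms of Wiener measure, and we remove the conditioning of $Z$ at the price of a constant factor. With $F^{(2)}:=E[F|\cF_{(-\infty,2]}]$, the left-hand side of the claim is at most
\begin{equation}\label{glue1}
\frac C{\sa(z)}\int_{\{h>0,\,|Z|\le1\}}\Lambda^{-1}\,\sa(h(2))\,e^{\beta\ell^{3/2}+C(1+\ell)}\;\sa(\tilde h(2))\,F^{(2)}(\tilde h).
\end{equation}
Here $h$ and $B$ are independent Brownian motions on $[0,2]$, and $m_1$ has been lowered to $\int_0^2h$. The processes
\[
\hat h:=\tilde h-z_0\eta=z+\int\theta\,\d h+\int\sqrt{1-\theta^2}\,\d B\quad\mbox{and}\quad\hat B:=\int\sqrt{1-\theta^2}\,\d h-\int\theta\,\d B
\]
are again independent Brownian motions. We have $h(2)=\ell(\hat h)+\mathcal N$, where $\mathcal N:=\int_1^2\sqrt{1-\theta^2}\,\d\hat B$, and $\ell(\hat h)=\ell+m_2+\ell(Z)$. By (E1), convexity of $z^{3/2}$, and Young's inequality,
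\[
\sa(h(2))\,e^{\beta\ell^{3/2}}\le e^{C(1+\ell)+C(1+\sqrt\ell)|h(2)-\ell|}\le e^{C(1+\ell^{5/4}+|m_2|^{5/3})+\mathcal N^2/4}
\]
on the domain of integration. There we also have $\tilde h>0$ and $\ell\le Cm_1$, and the factor
\[
\Xi:=\exp\Big(-\lambda\int_0^2\tilde h-z_0\int\varphi\,\d\hat h-\tfrac12z_0^2\|\varphi\|_2^2\Big)
\]
is at least $e^{-C(1+m_1)}$. So, for large $C_0$, \eqref{glue1} is at most
\[
\frac{e^{2P(\lambda)}}{2\,\sa(z)}\int e^{\mathcal N^2/4}\,\Xi\,\ind_{\{\tilde h>0\}}\,\sa(\tilde h(2))\,F^{(2)}(\tilde h).
\]
The first factor is independent of $\hat h$ and has mean at most $\sqrt2$. The Cameron-Martin formula for the shift $z_0\eta$ and \eqref{fs} finish the proof.
\end{proof}

\subsection{Localization}

\begin{lemma}\label{lem:local}
Let $J$ be divergence-free and $\delta\in(0,1]$. Let $\Psi$ be a cylinder function with $|\Psi|\le\delta L^{3/2}$ and $E\int_{-4L}^{4L}M_y|\nabla_y\Psi|^2\,\d y\le L$. Then there is $a\in[L,2L]$ such that
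\[
\Big|E\int_{-a}^aJ_y\,E[\nabla_y\Psi|\cF_{[-a,a]}]\,\d y\Big|\le C\|J\|\sqrt\delta\,L+o(L),
\]
where the term $o(L)$ does not depend on $\Psi$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Write $\Psi_{y,b}:=E[\nabla_y\Psi|\cF_{[-b,b]}]$ and $R:=\log L$. Martingale increments are orthogonal, so there is $a\in[L,2L]$ with
\begin{equation}\label{pigeon}
E\int_{-a}^aM_y|\Psi_{y,a+R}-\Psi_{y,a}|^2\,\d y\le CR .
\end{equation}
We carry out the gluing \eqref{glue} at $a$, and its mirror image at $-a$. We use independent processes $Z^\pm$ and independent parameters $s^\pm$, uniform on $[0,s_0]$, and denote their expectation by $E'$. Let $\tilde h$ be the resulting path and $\Lambda$ the product of the two weights. By Lemma~\ref{lem:glue} and the Markov property,
\begin{equation}\label{dominate}
E\big[\Lambda^{-1}E'F(\tilde h)\big]\le EF\quad\mbox{for}\quad F\ge0,
\end{equation}
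and this also holds with $s^+$ or $s^-$ frozen. In particular,
\begin{equation}\label{energy}
E[\Lambda^{-1}\mathsf e]\le L,\quad\mbox{where}\quad\mathsf e(h):=E'\int_{-4L}^{4L}M(\tilde h(y))\,|(\nabla_y\Psi)(\tilde h)|^2\,\d y .
\end{equation}
Let $\chi:=\vartheta(L^{-1/4}\Lambda)$, where $\vartheta$ is smooth and decreases from $1$ on $[0,\frac12]$ to $0$ on $[1,\infty)$. Where $\chi\ne0$, the functionals $m_1$ and $\ell$ at both ends are at most $C\log L$. Hence $\tilde h$ coincides with $Z^\pm$ outside $[-a-R,a+R]$ for large $L$. The function $G:=\chi\,E'\Psi(\tilde h)$ is a cylinder function, and therefore
\begin{equation}\label{test}
E\int J_y\nabla_yG\,\d y=0 .
\end{equation}
We estimate the contributions to \eqref{test} separately.

\proofstep{The cut-off}
We have $|\nabla_y\chi|\le C\Lambda\ind_{\{2\Lambda\ge L^{1/4}\}}$, and this gradient vanishes outside a set of bounded length. As $\Lambda$ and $M_0$ have all moments and $|\Psi|\le L^{3/2}$, the contribution is $o(1)$.

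\proofstep{The interior}
For $|y|<a$ and $\chi\ne0$, the Markov property of $Z^\pm$ gives
\[
\nabla_yE'\Psi(\tilde h)=E'\Psi_{y,a+R}(\tilde h)=\Psi_{y,a}(h)+E'(\Psi_{y,a+R}-\Psi_{y,a})(\tilde h).
\]
By \eqref{dominate} and \eqref{pigeon}, the last term contributes at most $C\|J\|(L\cdot L^{1/4}R)^{1/2}=o(L)$. In the first term we may replace $\chi$ by $1$ with an error $o(L)$, because $J^2/M_0$ is integrable and $\pi_\lambda(\chi\ne1)\to0$. What remains is the quantity to be estimated.

\proofstep{The junctions}
By symmetry we only treat the right junction, and we shift coordinates so that $a=0$. The gradient of $E'\Psi(\tilde h)$ vanishes for $y\ge2$. Put $p:=(D\Psi)(\tilde h)$ and $z:=\ell+z_0$. For $y\in[0,2]$, \eqref{glue} gives
\[
\nabla_y[\Psi(\tilde h)]=\theta p'(y)+2\theta'p(y)-\theta''\Big(\int_y^2p+\int_2^\infty p\,\partial_z\mathsf p_z\Big).
\]
Since $\partial_z\mathsf p_z=-\mathsf p_z'/\sqrt{2\lambda z}$, the last integral equals $(zp(2)+\int_2^\infty\mathsf p_zp')/\sqrt{2\lambda z}$. We compare the values of $p$ on $[1,2]$ with $\bar p:=\langle p,\varphi(\cdot-2)\rangle$. As $\tilde h\ge1$ on $[1,3]$ and $\tilde h\ge\mathsf p_z$ on $[2,\infty)$, we get
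\begin{equation}\label{junction}
\big|\nabla_yE'\Psi(\tilde h)\big|\le\theta E'|p'(y)|+C\sqrt z\,\ind_{[1,2]}(y)\Big(E'\int_1^R\tilde h|p'|+|E'\bar p|\Big).
\end{equation}
By \eqref{mob} and monotonicity, $\theta^2M(h)\le CM(\tilde h)$ on $[0,2]$. By \eqref{cost}, $E'\int_1^R\tilde h^2/M(\tilde h)\le C\log^2L$ where $\chi\ne0$. So by \eqref{energy} the first two terms in \eqref{junction} contribute at most $C\|J\|L^{5/8}\log^2L=o(L)$. The last one contributes at most $C\|J\|(E[\Lambda|E'\bar p|^2])^{1/2}$. It remains to prove that
\begin{equation}\label{goal}
E\big[\Lambda\,|E'\bar p|^2\big]\le C\delta L^2 .
\end{equation}

\proofstep{Proof of \eqref{goal}}
Let $\tilde h^0$ and $\mathsf e^0$ be the path and the energy \eqref{energy} with $s^+=0$. We let a bump travel into the independent part of the path. For $b\ge2$ put $e^b:=s_0\varphi(\cdot-b)$ and $\Xi(b):=E'\Psi(\tilde h^0+e^b)$. Since $s^+$ is uniform,
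\[
s_0\,E'\bar p=\Xi(2)-E'\Psi(\tilde h^0).
\]
With $\mathsf R^b:=e^{\lambda s_0}R_{e^b}(Z^+)$, the shift in (E5) gives
\[
\Xi(b)=E'\big[\mathsf R^b\,\Psi(\tilde h^0)\big],\qquad\Xi'(b)=E'\Big[\mathsf R^b\int e^b(y)\,(\nabla_y\Psi)(\tilde h^0)\,\d y\Big].
\]
Where $\mathsf R^b\ne0$ we have $e^b\le Z^+\le\tilde h^0$ on $[b,b+1]$, so that $(e^b)^2/M(\tilde h^0)\le C(Z^++1/Z^+)$. By (E1) and (E3), $E'[(\mathsf R^b)^2\int_b^{b+1}(Z^++1/Z^+)]\le C$. Hence $\int_2^{2+L}|\Xi'|^2\le C\mathsf e^0$. By (E2) and (E5), $E'|r^{-1}\int_2^{2+r}\mathsf R^b\,\d b-1|\le Cr^{-1/2}$. Comparing $\Xi(2)$ with the average of $\Xi$ over $[2,2+r]$ yields
\[
|E'\bar p|^2\le C\big(r\,\mathsf e^0+\delta^2L^3/r\big)\quad\mbox{for all}\quad r\in(0,L].
\]
We choose $r=\delta L/\Lambda^2$. Then \eqref{energy} and $E\Lambda^3\le C$ give \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:divcurl}]
By stationarity we may apply Lemma~\ref{lem:small} on $[-4L,4L]$. After division by $C(1+\|\xi\|)(1+|\alpha|)$, the resulting $\Psi$ satisfies the assumptions of Lemma~\ref{lem:local}. By martingale convergence, $E\int_{-a}^aJ_y\,E[\xi_y|\cF_{[-a,a]}]\,\d y=2aE[J\xi]+o(L)$. For large $L$ we conclude that
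\[
\big|E[J\xi]-\alpha E[J]\big|\le C_{J,\xi}\sqrt\delta\,(1+|\alpha|).
\]
The same estimate holds, with the same $\alpha$, for the flux $h(0)$. It forces $\alpha\to E[h(0)\xi]/\rho$ as $\delta\searrow0$, and the claim follows.
\end{proof}

\begin{corollary}\label{cor:kappa}
The function $\kappa$ is smooth, and $\rho^2/E[h(0)^2/M_0]\le\kappa(\rho)\le EM_0\le C\rho$. If $\xi$ is closed and $M_0\xi$ is divergence-free, then with $\zeta:=E[h(0)\xi]/\rho$,
\[
E[M_0\xi]=\kappa(\rho)\zeta\quad\mbox{and}\quad E[M_0\xi^2]\ge\kappa(\rho)\zeta^2 .
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:kappa}]
Let $\xi^\circ$ be the element of least norm in the closure of $\{1+\bar\nabla G\}$ in $\cH$. Then $M_0\xi^\circ$ is divergence-free and $E[M_0\xi^\circ]=\|\xi^\circ\|^2=\kappa(\rho)$. The bounds follow from $\rho=E[h(0)\xi^\circ]$ and from the choice $G=0$. As $M_0\xi$ is divergence-free, $E[M_0\xi]=E[M_0\xi\xi^\circ]$. This equals $\kappa(\rho)\zeta$ by Proposition~\ref{prop:divcurl} with $J=M_0\xi^\circ$. The Cauchy-Schwarz inequality gives the bound on $E[M_0\xi^2]$.

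The map $h\mapsto\rho h(\cdot/\rho^2)$ sends $\pi_{\lambda(1)}$ to $\pi_{\lambda(\rho)}$ and preserves the linear space $\{\bar\nabla G\}$. Hence
\begin{equation}\label{scaling}
\kappa(\rho)=\inf_GE_{\lambda(1)}\big[M(\rho h(0))\,(1+\bar\nabla G)^2\big].
\end{equation}
By \eqref{mob}, these quadratic forms are coercive on the fixed space $L^2(M_0\,\d\pi_{\lambda(1)})$, and they depend smoothly on $\rho$ in the operator norm. So the minimizer and the minimum are smooth in $\rho$.
\end{proof}

\section{Uniform bounds and the two-scale limit}\label{sec:bounds}

From now on we assume \eqref{prepared}.

\subsection{Entropy estimates}\label{sec:entropy}
We first check closability. Let $j\in C^\infty(\T_N)$ and $\chi=G\min_y\vartheta(h(y))$, with $G$ and $\vartheta$ as in \eqref{classx}. Integration by parts in the direction $-j'$ bounds $|\int\chi\int j\nabla F\,\d y\,\d\nu_N|$ by a multiple of $\|F\|_{L^2(\nu_N)}$. The fields $\chi j/\sqrt M$ span a dense subspace of $L^2(\d y\,\d\nu_N)$. So $\sqrt M\nabla$ has a densely defined adjoint and is closable. The closure inherits the chain and product rules. Functions of the mass have zero gradient, so the semigroup commutes with multiplication by them.

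Fix $T>0$. Let $\EE_N$ denote integration over $t\in[0,T]$, over $x,x^*\in\T$, and over a path with law $f_t\nu_N$. Under $\EE_N$ the symbols $h$ and $h^*$ stand for this path shifted by $Nx$ and by $Nx^*$. We write $\EE_N^\tau$ for the restriction to $t\le\tau$, and we use probabilistic language although the total mass is $T$. The force and the specific entropy are
\[
\xi_y^N:=2N\,\ind_{\{f_t>0\}}\frac{\nabla_{Nx+y}\sqrt{f_t}}{\sqrt{f_t}},\quad\xi^N:=\xi_0^N,\qquad S_N(t):=\frac1N\int\log\frac{\d(f_t\nu_N)}{\d\mu_N}\;f_t\,\d\nu_N .
\]
For $F_t(h)=\int_\T\psi(t,x)\,G(\tau_{Nx}h)\,\d x$ with smooth $\psi$ and a cylinder function $G$, we have
\begin{align}
\EE_N^\tau\big[M_0|\xi^N|^2\big]&\le4N\int_0^\tau\cE_N(\sqrt{f_t})\,\d t\le S_N(0)-S_N(\tau),\label{dissipation}\\
\Big[\int F_tf_t\,\d\nu_N\Big]_{t=0}^\tau&=\EE_N^\tau\Big[G\,\partial_t\psi-N\psi\int M_y\,\xi_y^N\,\nabla_yG\,\d y\Big],\label{weakG}\\
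\Big[\int\!\!\int_\T\psi\,h(Nx)\,\d x\,f_t\,\d\nu_N\Big]_{t=0}^\tau&=\EE_N^\tau\big[h(0)\,\partial_t\psi-M_0\xi^N\partial_x\psi\big].\label{weakh}
\end{align}
If $f_0$ is bounded above and away from zero, these follow from the chain rule. The general case follows by truncating $f_0$ and using weak compactness of $\sqrt{f_t}$ in the form domain. For \eqref{weakG} and \eqref{weakh} one also uses that $\int M(h)$ is bounded by a multiple of the conserved mass.

\begin{lemma}\label{lem:static}
\begin{enumerate}
\item[(a)] For continuous positive $\lambda$ we have $N^{-1}\log Z_{N,\lambda}\to-\int_\T P(\lambda)$. Under laws with entropy $o(N)$ relative to $\nu_{N,\lambda}$, we have $\int\psi\,h(Nx)\,\d x\to\int\psi P'(\lambda)$ in $L^1$ for $\psi\in C(\T)$.
\item[(b)] We have $S_N(0)\to\int U(\rho_0)$. With $C$ independent of $t$ and $T$, we have $|S_N(t)|\le C$ and $\EE_N[h(0)+h(0)^{-3/2}]\le CT$.
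\item[(c)] For $r,\eps>0$ there is $\delta>0$ such that, for large $N$, $\EE_N\ind_A(h)\le\eps$ whenever $A\in\cF_{[-r,r]}$ and $\pi_1(A)\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
(a) If $\lambda$ takes the values $\lambda_1,\dots,\lambda_k$ on equal arcs, then the Feynman-Kac formula gives $Z_{N,\lambda}=\operatorname{tr}\prod_ie^{-NH_{\lambda_i}/k}$. This is asymptotic to a positive multiple of $e^{-N\sum_iP(\lambda_i)/k}$, since ground states have positive overlaps. The general case follows by monotonicity. For the second claim let $X$ be the difference of the two sides. The first claim for $\lambda\pm s\psi$ gives $\limsup N^{-1}\log\int e^{sN|X|}\,\d\nu_{N,\lambda}\le Cs^2$. Now apply the entropy inequality and let $s\searrow0$.

(b) The first claim follows from (a) and \eqref{legendre}. By \eqref{dissipation} and conservation of mass, $0\le H(f_t\nu_N|\nu_N)\le CN$, which bounds $S_N$. By Hardy's inequality, $H_{1/2}-z^{-3/2}\ge\frac12H_1-C$. So $\int\exp\big(\int(\frac h2+h^{-3/2})\big)\d\nu_N\le e^{CN}$, and the entropy inequality gives the last claim.

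(c) Fix $s>0$ and place $k=\lfloor(N-1)/(2r)\rfloor$ adjacent intervals of length $2r$ in $\T_N$. Consider the transfer operator on one of them with the additional weight $e^{s\ind_A}$. As $\pi_1(A)\to0$, it tends to $e^{-2rH_1}$ in the Hilbert-Schmidt norm, by dominated convergence. So its norm is at most $1$ for small $\delta$, and the $\nu_N$-integral of the product of the $k$ weights is at most $Z_{N,1}^{-1}\operatorname{tr}e^{-H_1}\le e^{CN}$. We apply the entropy inequality and average over rotations. This gives $\EE_N\ind_A\le CTr/s$.
\end{proof}

\subsection{Local equilibrium}
By Lemma~\ref{lem:static}~(c), the laws of $(t,x,x^*,h,h^*)$ are tight, with paths in $C(\R;(0,\infty))$. We pass to a convergent subsequence and write $\EE$ and $\EE^\tau$ for the limit. By Lemma~\ref{lem:static}~(c) and Lusin's theorem,
\begin{equation}\label{setwise}
\EE_N\big[\psi(t,x,x^*)F(h)F^*(h^*)\big]\to\EE\big[\psi(t,x,x^*)F(h)F^*(h^*)\big]
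\end{equation}
for all bounded measurable $\psi$ and all bounded measurable local $F,F^*$.

\begin{proposition}[local equilibrium]\label{prop:local}
Under $\EE$ the limit $\varrho:=\lim_{r\to\infty}r^{-1}\int_0^rh$ exists in $(0,\infty)$. Given $(t,x,x^*,h^*,\varrho)$, the law of $h$ is $\pi_{\lambda(\varrho)}$. The same holds with $h$ and $h^*$ exchanged. Moreover,
\begin{equation}\label{lsc}
\liminf_{N\to\infty}\int_0^\tau S_N(t)\,\d t\ge\EE^\tau U(\varrho).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Fix $B$, and put $g:=\sqrt{f_t}$ and $\bar g:=\gamma_{Nx+B}\,g$. We claim that
\begin{equation}\label{oneblock}
\int_0^T\!\!\int_\T\|g-\bar g\|_{L^2(\nu_N)}^2\,\d x\,\d t\to0 .
\end{equation}
We omit the shift by $Nx$. Let $K:=\{\min_Bh\ge\eps\}$, $\mathcal A:=\{\gamma_B(K)\ge1-\delta\}$ with $\delta\le\frac12$, and $\hat g:=\ind_{\mathcal A}\gamma_B(g|K)$. As $\bar g$ is the orthogonal projection of $g$,
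\[
\|g-\bar g\|^2\le\|g-\hat g\|^2\le\int_{K\cap\mathcal A}(g-\hat g)^2\,\d\nu_N+\int_{K^c\cup\mathcal A^c}f_t\,\d\nu_N+2\delta .
\]
After integration in $(t,x)$, the first term is at most $C_{B,\eps}N^{-2}$ by \eqref{poincare2} and \eqref{dissipation}. The second is small for small $\eps$ by Lemma~\ref{lem:static}~(c). This proves \eqref{oneblock}.

By \eqref{oneblock} we may replace $f_t$ by $\bar g^2$ in \eqref{setwise}. Hence $\EE[\psi\,(F-\gamma_BF)(h)F^*(h^*)]=0$. So the law of $h$ given $(t,x,x^*,h^*)$ is invariant under all $\gamma_B$. It is also translation invariant, as the substitution $x\mapsto x+y/N$ shows. Lemma~\ref{lem:gibbs} and the ergodic theorem give the first assertions.

For \eqref{lsc}, let $U_n(z):=\max_{i\le n}(P(\lambda_i)-\lambda_iz)$, where $(\lambda_i)$ is dense in $(0,\infty)$, and let $\bar h^r:=r^{-1}\int_0^rh$. Divide $\T_N$ into $k=\lfloor(N-1)/r\rfloor$ intervals of length $r$ and a remainder $I$. Since $\|e^{-r(H_\lambda-P(\lambda))}\|=1$,
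\[
\int\exp\Big(\sum_{i<k}r\,U_n(\bar h^r\circ\tau_{ir})-\int_Ih\Big)\d\mu_N\le Cn^k .
\]
The entropy inequality, averaged over rotations, gives $\int_0^\tau S_N\ge\EE_N^\tau U_n(\bar h^r)-Tr^{-1}\log n-o(1)$. The function $U_n(z)+z\min_{i\le n}\lambda_i$ is continuous and positive. Therefore
\[
\liminf_N\EE_N^\tau U_n(\bar h^r)\ge\EE^\tau U_n(\bar h^r)-CT\min_{i\le n}\lambda_i.
\]
Let $r\to\infty$ and then $n\to\infty$, and recall \eqref{legendre}.
\end{proof}

\subsection{The limiting force}
By \eqref{dissipation} and Lemma~\ref{lem:static}~(b), $\sqrt{M_0}\,\xi^N$ is bounded in $L^2(\EE_N)$. Along a further subsequence there is therefore $\xi=\xi(t,x,h)$ with $\EE[M_0\xi^2]<\infty$ and
\begin{equation}\label{twoscale}
\EE_N\big[\psi(t,x)F(h)\sqrt{M_0}\,\xi^N\big]\to\EE\big[\psi(t,x)F(h)\sqrt{M_0}\,\xi\big].
\end{equation}
This holds first for bounded continuous $\psi$ and $F$. By Lemma~\ref{lem:static}~(c) it extends to $\psi$ and $F$ as in \eqref{setwise}. Substituting $x\mapsto x-y/N$ and truncating, we also obtain
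\begin{equation}\label{twoscale2}
\EE_N\Big[\psi\int_Bk(y,h)\sqrt{M_y}\,\xi_y^N\,\d y\Big]\to\EE\Big[\psi\int_Bk(y,h)\sqrt{M_y}\,\xi_y\,\d y\Big]
\end{equation}
for continuous $\psi$ and for measurable $k$ that is local in $h$ and has $\int_Bk^2\,\d y$ bounded.

\begin{proposition}[flux and dissipation]\label{prop:flux}
With $\zeta:=\varrho^{-1}\EE[h(0)\xi\,|\,t,x,\varrho]$, we have
\[
\EE[M_0\xi\,|\,t,x,\varrho]=\kappa(\varrho)\zeta\quad\mbox{and}\quad\EE[M_0\xi^2\,|\,t,x,\varrho]\ge\kappa(\varrho)\zeta^2 .
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
We verify the hypotheses of Corollary~\ref{cor:kappa} for $\xi(t,x,\cdot)$ under $\pi_{\lambda(\varrho)}$, for almost all $(t,x,\varrho)$.

\proofstep{The flux is divergence-free}
Let $G$ be a cylinder function. Choose $0\le k\in C_c^\infty$ equal to $1$ on the supports of its kernels, and $\vartheta\in C_c^\infty(\R)$ equal to $1$ near $0$. For $G^A:=G\,\vartheta(\langle h,k\rangle/A)$, the integral $\int M_y|\nabla_yG^A|^2\,\d y$ is bounded, because $|k'|^2\le Ck$ and $M(z)\le Cz$. We divide \eqref{weakG} for $G^A$ by $N$, use \eqref{twoscale2}, and let $A\to\infty$. This gives
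\[
\EE\Big[\psi\int M_y\xi_y\nabla_yG\,\d y\Big]=0 .
\]
Now multiply $G$ by $\sigma(r^{-1}\langle h,\varphi(\cdot/r)\rangle)$ with $\sigma\in C_b^1$. As $r\to\infty$ this factor tends to $\sigma(\varrho)$, and its gradient is $O(r^{-2})$ on an interval of length $r$. So the identity persists with $\psi\sigma(\varrho)$ in place of $\psi$. It remains to let $G$ run through a countable dense family.

\proofstep{The force is closed}
Fix $B$. On each fiber let $\Pi$ be the orthogonal projection in $L^2(\d y\,\d\gamma_B)$ onto the complement of the fields $\sqrt M\nabla\Psi$, where $\Psi$ is a cylinder function. It depends measurably on $m_B$ and the two boundary values, as Gram-Schmidt orthogonalization of a countable dense family shows. Let $k(y,h|_B)$ be bounded and measurable, and let $F$ be bounded, local, and $\cG_B$-measurable. With $g,\bar g$ as in \eqref{oneblock}, and again omitting the shift,
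\[
\int_0^T\!\!\int_\T\psi\int F\,\bar g\int_B(\Pi k)\,\sqrt{M_y}\;2N\nabla_yg\,\d y\,\d\nu_N\,\d x\,\d t=0 .
\]
By \eqref{dissipation}, $2N\sqrt M\nabla g$ is bounded in $L^2$. Let $k^A:=\ind_{\{|\Pi k|\le A\}}\Pi k$ and $\eps_A:=\gamma_B\int_B|\Pi k-k^A|^2$. The local functions $\eps_A$ are uniformly bounded and tend to $0$ as $A\to\infty$. As $\bar g^2\le\gamma_Bf_t$, replacing $\Pi k$ by $k^A$ costs at most $C(\EE_N\eps_A)^{1/2}$. After this, replacing $\bar g$ by $g$ costs $o(1)$ by \eqref{oneblock}. We apply \eqref{twoscale2} and \eqref{setwise} and let $A\to\infty$. The result is
\[
\EE\Big[\psi F\int_B(\Pi k)\sqrt{M_y}\,\xi_y\,\d y\Big]=0.
\]
So $\Pi(\sqrt M\xi)=0$ on almost every fiber. That is, $\xi$ is fiberwise a limit of gradients from a countable family. Selecting among finitely many of them in a $\cG_B$-measurable way gives $B$-cylindrical approximations. Hence $\xi$ is closed.
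\end{proof}

\section{Convergence to the diffusion equation}\label{sec:limit}

\subsection{Recovering the pressure gradient}
Let $\Phi$ be a primitive of $\kappa U''$, so that \eqref{pde} reads $\partial_t\rho=\partial_x^2\Phi(\rho)$. As $\kappa(z)\le Cz$, we have $|\Phi(z)|\le C(1+z^{-2})$. Let $\varrho^*$ be the mean height of $h^*$, and put $\mathsf P:=3U(\varrho)$ and $\mathsf P^*:=3U(\varrho^*)$. By \eqref{lsc}, the variables $\mathsf P$, $\mathsf P^*$, and $\Phi(\varrho)$ are integrable.

Let $\Delta\in[0,1)$ be the representative of $x^*-x$, and define
\[
\Sigma_N:=\frac1N\int_0^{N\Delta}h(y)\,\xi_y^N\,\d y,\qquad\Sigma_N^A:=\frac1N\int_0^{N\Delta}h(y)\,\xi_y^N\,\ind_{[1/A,A]}(h(y))\,\d y\quad\mbox{for}\quad A\in\N .
\]
For each $A$, the sequence $\Sigma_N^A$ is bounded in $L^2(\EE_N)$. Along a further subsequence it has a limit $\Sigma^A(t,x,x^*,h,h^*)\in L^2(\EE)$ in the sense of \eqref{twoscale}. Mass and flux could still escape to large heights. We measure this by the nonnegative defects
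\[
\mathfrak m(\tau):=\lim_N\EE_N^\tau h(0)-\EE^\tau\varrho,\qquad\mathfrak d(\tau):=\lim_{A\to\infty}\liminf_N\EE_N^\tau\big[h(0)|\xi^N|\ind_{\{h(0)>A\}}\big].
\]
The first limit exists by conservation of mass. By \eqref{cost}, \eqref{dissipation}, and Lemma~\ref{lem:static}~(b),
\begin{equation}\label{l1}
\EE_N\big[h(0)|\xi^N|\big]\le C\sqrt T,\qquad\EE_N\big[h(0)|\xi^N|\ind_{\{h(0)<1/A\}}\big]\le C\sqrt TA^{-1/4}.
\end{equation}

\begin{proposition}\label{prop:gradient}
For smooth $\psi(t,x)$ we have $\big|\EE^\tau[\psi\,\kappa(\varrho)\zeta+\Phi(\varrho)\,\partial_x\psi]\big|\le C\|\psi\|_\infty\,\mathfrak d(\tau)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:gradient}]
We first identify pressure differences and then apply a chain rule.

\proofstep{Step 1: Pressure differences}
By \eqref{cost} and dominated convergence, \eqref{pair} extends to $F=g^2$ for bounded $g$ in the form domain. By truncation and Lemma~\ref{lem:static}~(b), it then extends to $F=f_t$ for almost every $t$. We apply it at $a=Nx$ and $b=N(x+\Delta)$. The two windows contribute $O(1/N)$ to the left-hand side. By \eqref{setwise}, Proposition~\ref{prop:local}, \eqref{meanY}, and \eqref{legendre},
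\begin{equation}\label{difference}
\lim_N\EE_N[\Xi\,\Sigma_N]=\EE\big[\Xi\,(\mathsf P-\mathsf P^*)\big].
\end{equation}
Here $\Xi$ is any finite sum of terms $\sigma(t,x,x^*)\chi(h)\chi^*(h^*)$, with $\chi,\chi^*\in\mathcal X$ and with $\sigma$ continuous and vanishing near $x=x^*$. Let $O:=\{t<\tau,\ 0<\Delta<\eps\}$. Every measurable function of modulus at most $\ind_O$ is a limit in measure of such sums obeying the same bound. Hence \eqref{difference} and \eqref{l1} give
\begin{equation}\label{tv}
\EE\big[\ind_O|\mathsf P-\mathsf P^*-\Sigma^A|\big]\le\liminf_N\EE_N\big[\ind_O|\Sigma_N-\Sigma_N^A|\big]\le\frac{\eps^2}2\big(\mathfrak d(\tau)+o_A(1)\big),
\end{equation}
where $o_A(1)\to0$ as $A\to\infty$, uniformly in $\eps$. In the same way,
\begin{equation}\label{twoblock}
\EE\big[\ind_{\{\Delta<\eps\}}|\mathsf P-\mathsf P^*|\big]\le C\sqrt T\,\eps^2\quad\mbox{for}\quad0<\eps\le1 .
\end{equation}

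\proofstep{Step 2: Chain rule}
Put $b(z,z^*):=(\Phi(z^*)-\Phi(z))/(3U(z)-3U(z^*))$. Since $3U'(z)=-zU''(z)$, this function is bounded and continuous on $(0,\infty)^2$, with $b(z,z)=\kappa(z)/z$. The law of $(t,x^*,h^*)$ equals that of $(t,x,h)$, and each triple is independent of $\Delta$. Therefore
\[
\frac2{\eps^2}\,\EE\big[\ind_O\,\psi\,b(\varrho,\varrho^*)(\mathsf P-\mathsf P^*)\big]=\frac2{\eps^2}\,\EE\big[\ind_O\,\psi\,(\Phi(\varrho^*)-\Phi(\varrho))\big]\to-\EE^\tau[\Phi(\varrho)\,\partial_x\psi]
\]
as $\eps\searrow0$. In view of \eqref{tv}, it suffices to show that for fixed $A$,
\begin{equation}\label{chain}
\frac2{\eps^2}\,\EE\big[\ind_O\,\psi\,b(\varrho,\varrho^*)\,\Sigma^A\big]\to\EE^\tau\Big[\psi\,\frac{\kappa(\varrho)}\varrho\,h(0)\,\xi\,\ind_{[1/A,A]}(h(0))\Big],
\end{equation}
since the right-hand side tends to $\EE^\tau[\psi\kappa(\varrho)\zeta]$ as $A\to\infty$.

Let $z,z^*,z'$ be the averages of the path over the intervals of length $r$ starting at $0$, at $N\Delta$, and at the integration variable $y$ in $\Sigma_N^A$. The left-hand side of \eqref{chain} equals $\lim_r\lim_N2\eps^{-2}\EE_N[\ind_O\psi\,b(z,z^*)\Sigma_N^A]$. Inside the $y$-integral we replace $\psi(t,x)b(z,z^*)$ by $\psi(t,x+y/N)b(z',z')$. By \eqref{twoscale}, the new expression converges to the right-hand side of \eqref{chain}. To bound the error, note that for every $\delta>0$,
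\[
|b(z,z^*)-b(z',z')|^2\le\delta+C\ind_{\{z'\notin[\delta,1/\delta]\}}+C_\delta\big(\min\{|z-z'|,1\}+\min\{|z^*-z'|,1\}\big).
\]
Each term involves at most two of the three points. By \eqref{setwise}, the ergodic theorem, and \eqref{twoblock}, the average of the right-hand side vanishes in the successive limits $N\to\infty$, $r\to\infty$, $\eps\searrow0$, and $\delta\searrow0$. The integrand of $\Sigma_N^A$ is bounded in $L^2$, so the Cauchy-Schwarz inequality proves \eqref{chain}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $\bar\lambda:=\lambda(\rho)$ and $\bar\zeta:=-\partial_x\bar\lambda=U''(\rho)\partial_x\rho$, so that $\partial_t\rho=\partial_x(\kappa(\rho)\bar\zeta)$. The specific relative entropy is
\[
\mathsf H_N(t):=\frac1NH\big(f_t\nu_N\,\big|\,\nu_{N,\bar\lambda(t,\cdot)}\big)=S_N(t)+\int\!\!\int_\T\bar\lambda\,h(Nx)\,\d x\,f_t\,\d\nu_N+\frac1N\log Z_{N,\bar\lambda(t,\cdot)} .
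\]
It is bounded on $[0,T]$, uniformly in $N$. Every sequence $N\to\infty$ has a subsequence as above, and it suffices to show that $\mathsf H:=\limsup_N\mathsf H_N$ vanishes along it.

Let $U(z|\rho):=U(z)-U(\rho)-U'(\rho)(z-\rho)=U(z)+\bar\lambda z-P(\bar\lambda)$. By \eqref{lsc}, Lemma~\ref{lem:static}~(a), and Fatou's lemma applied to $(\bar\lambda-\min\bar\lambda)h(0)$,
\begin{equation}\label{lower}
\EE^\tau U(\varrho|\rho)+(\min\bar\lambda)\,\mathfrak m(\tau)\le\liminf_N\int_0^\tau\mathsf H_N\,\d t\le\int_0^\tau\mathsf H\,\d t .
\end{equation}
On the other hand, \eqref{prepared}, \eqref{dissipation}, \eqref{weakh}, and Lemma~\ref{lem:static}~(a) give
\[
\mathsf H_N(\tau)\le\EE_N^\tau\big[-M_0|\xi^N|^2+M_0\xi^N\bar\zeta+h(0)\,\partial_t\bar\lambda\big]-\int_0^\tau\!\!\int_\T\rho\,\partial_t\bar\lambda+o(1).
\]
On $\{h(0)\le A\}$ we pass to the limit by \eqref{setwise}, \eqref{twoscale}, and weak lower semicontinuity. On $\{h(0)>A\}$ the mobility is comparable to $h(0)$. There, for any prescribed $C_1$, the integrand is at most $-C_1h(0)|\xi^N|+Ch(0)$. Letting $A\to\infty$ and using Proposition~\ref{prop:flux}, we find
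\[
\mathsf H(\tau)\le\EE^\tau\big[\kappa(\varrho)(\zeta\bar\zeta-\zeta^2)+(\varrho-\rho)\,\partial_t\bar\lambda\big]-C_1\mathfrak d(\tau)+C\mathfrak m(\tau).
\]
We use $\zeta\bar\zeta-\zeta^2\le\bar\zeta^2-\zeta\bar\zeta$, and apply Proposition~\ref{prop:gradient} with $\psi=\bar\zeta$. For large $C_1$ the defect $\mathfrak d$ is absorbed, and
\[
\mathsf H(\tau)\le\EE^\tau\Gamma(\varrho)+C\mathfrak m(\tau),\quad\mbox{where}\quad\Gamma(z):=\kappa(z)\bar\zeta^2+\Phi(z)\,\partial_x\bar\zeta+(z-\rho)\,\partial_t\bar\lambda .
\]
Integration by parts gives $\int_\T\Gamma(\rho)\,\d x=0$. Moreover, $\partial_t\bar\lambda=-\kappa'(\rho)\bar\zeta^2-\Phi'(\rho)\partial_x\bar\zeta$ by \eqref{pde}, which means that $\Gamma'(\rho)=0$. For $z$ close to $0$ or $\infty$ we have $|\Gamma(z)|\le C(z+z^{-2})\le CU(z|\rho)$. Together with Taylor's formula this shows $|\Gamma(z)-\Gamma(\rho)|\le CU(z|\rho)$ for all $z>0$. Hence $\mathsf H(\tau)\le C\int_0^\tau\mathsf H$ by \eqref{lower}, and Gr\"onwall's lemma gives $\mathsf H=0$. The convergence of $u$ follows from Lemma~\ref{lem:static}~(a).
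\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spread}]
Define the increasing limit
\[
c_0:=\lim_{A\to\infty}\inf_GE_{\lambda(1)}\big[\min\{h(0)^3,Ah(0)\}\,(1+\bar\nabla G)^2\big].
\]
As in Corollary~\ref{cor:kappa}, $1/E_{\lambda(1)}[h(0)^{-1}]\le c_0\le E_{\lambda(1)}[h(0)^3]$. Given $A$ and $\eps$, for small $\rho$ and all $z>0$ we have
\[
(1-\eps)\min\{z^3,Az\}\le\rho^{-3}M(\rho z)\le\min\{z^3,C\rho^{-2}z\}.
\]
So \eqref{scaling} gives $\kappa(\rho)/\rho^3\to c_0$. Consequently $\Phi_m(z):=\Phi(mz)-\Phi(m)$ converges to $D\log z$, locally uniformly, as $m\searrow0$.

Let $\rho^m$ solve \eqref{pde} with initial value $mw_0^m$. Then $w^m(t):=m^{-1}\rho^m(mt)$ solves $\partial_tw^m=\partial_x^2\Phi_m(w^m)$. A direct computation shows that $\partial_tw=D\partial_x^2\log w$ (for explicit solutions of this equation see \cite{Rosenau}). Fix $s>0$ and put $v:=w(s+\cdot)$, which is bounded above and away from zero. Both $w^m$ and $v$ are probability densities, and $\Phi_m$ is increasing. Thus
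\[
\frac12\frac{\d}{\d t}\|w^m-v\|_{\dot H^{-1}}^2=-\int_\T(\Phi_m(w^m)-D\log v)(w^m-v)\le2\|\Phi_m(v)-D\log v\|_\infty\to0 .
\]
On probability measures on $\T$, weak convergence is equivalent to convergence in $H^{-1}$. Hence $\limsup_m\|w^m(t)-w(t+s)\|_{\dot H^{-1}}\le\|\delta_0-w(s)\|_{\dot H^{-1}}$. Letting $s\searrow0$ shows that $w^m(t)\to w(t)$ weakly, and Theorem~\ref{th:main} gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uncut}]
The proofs of \eqref{dissipation}, Lemma~\ref{lem:static}, Proposition~\ref{prop:local}, and \eqref{twoblock} use only the present assumptions on $M$, and the constant in \eqref{twoblock} does not depend on $T$. Since $S_N(t)\le S_N(0)$, \eqref{lsc} gives $\EE\,\mathsf P^*\le3T\int U(\rho_0)$. By \eqref{twoblock} with $\eps=1$, we have $\EE[\ind_I(x)\mathsf P]\le|I|\,\EE\,\mathsf P^*+C\sqrt T$. Hence
\[
\frac1{T|I|}\,\EE\big[\ind_I(x)\,\varrho^{-2}\big]\le\int_\T\rho_0^{-2}+\frac C{|I|\sqrt T}.
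\]
The claim follows from Jensen's inequality and $\liminf_N\EE_N[\ind_I(x)h(0)]\ge\EE[\ind_I(x)\varrho]$.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

The linear growth of $M$ is what allows the relative entropy to control the flux carried by large heights. We expect Theorem~\ref{th:main} to hold for $M(z)=z^3$ as well. A proof seems to require a bound on rare high droplets that the entropy does not provide. It would also be interesting to start from a dry substrate, where the specific entropy is infinite, and to take the two limits in Corollary~\ref{cor:spread} simultaneously.

\medskip

If $M(z)\le z^n$ and $M(z)/z^n\to1$ as $z\searrow0$, where $1<n\le3$, then the argument for Corollary~\ref{cor:spread} shows that $\kappa(\rho)/\rho^n$ has a positive limit. For thin films, \eqref{pde} thus takes the form $\partial_t\rho=c\,\partial_x(\rho^{n-4}\partial_x\rho)$. For $n>2$ its similarity exponent is $1/(n-2)$, whereas balancing the noise term gives $1/(n+1)$.

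\medskip

Our results concern the continuum equation. The entropic pressure is generated on the lateral scale $u^2/N$. A discretization or a colored noise that does not resolve this scale, for instance in the precursor film, may follow a different law. It remains open to describe this crossover and to locate the range in which the exponent $\frac14$ of \cite{DMS} is observed.

\end{document}
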